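# Quasipolynomial bounds for sparse exponential sums and for sums over small subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain proved that $\sum_x e_p(a_1h_1^x+\dots+a_th_t^x)$ has a power saving $p^{-\delta}$ when the $h_i$ and their ratios have order at least $p^\varepsilon$. Even for $t=1$, which is the Bourgain–Glibichuk–Konyagin theorem, the best known $\delta$ is exponentially small in $1/\varepsilon$. We show that $1/\delta$ can be taken quasipolynomial in $t/\varepsilon$. In particular, a subgroup $G\le\mathbb F_p^*$ is equidistributed once $\log|G|\ge\log p/\exp((\log\log p)^c)$. The previous range was $\log|G|\gg\log p/\log\log p$.

## 1. Introduction

Write $e_p(z)=e^{2\pi iz/p}$. Garaev, Rudnick and Shparlinski [GRS] study the sums
$$\sum_{x=1}^{p-1}e_p(a_1h_1^x+\dots+a_th_t^x).$$
These are equivalent to sums with sparse polynomials, and they model the sums attached to the quantum cat map. Those authors prove bounds on average and name pointwise bounds as the ultimate goal.

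### Previous results

Suppose that all $h_i$ and all $h_i/h_j$ with $i\ne j$ have order at least $p^\varepsilon$.

* Bourgain [B1] obtained a saving $p^{-\delta}$ with a non-explicit $\delta(\varepsilon,t)>0$. Peluse [P] extended this to matrix groups. As [GRS] point out, an attempt to make Bourgain's $\delta$ explicit has a gap.
* For $t=1$ the sum runs over a subgroup $G$, and the saving is due to Bourgain, Glibichuk and Konyagin [BGK]. Following Bourgain [B3] and Garaev [Ga], Shkredov [Sh, Corollary 16] obtained $\delta=\varepsilon2^{-7-2/\varepsilon}$; see also [Kw]. These bounds give $o(|G|)$ only for $\log|G|\gg\log p/\log\log p$.
* For the weaker problem of writing every residue as a sum of elements of $G$, the known bound in terms of $\varepsilon$ is $O(4^{1/\varepsilon})$ summands [GK, CC].

In the known estimates for these sums, each doubling of the number of summands gains a fixed power of $|G|$ in the additive energy. Inserting better incidence bounds into that scheme, even the sharp ones of [Le, MX], leaves the dependence on $1/\varepsilon$ exponential.

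### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $0<\varepsilon\le1$. Let $u:\mathbb Z\to\mathbb F_p$ be a nonzero linear recurrence sequence of order $t$, with characteristic roots $h_1,\dots,h_t\in\overline{\mathbb F}_p^{\,*}$. Suppose that every $h_i$, and every $h_i/h_j$ with $i\ne j$, has order at least $p^\varepsilon$. Then for all $N\ge p^\varepsilon$,
$$\Big|\sum_{x=1}^Ne_p(u(x))\Big|\le4Np^{-\delta},\qquad \delta=\delta(\varepsilon,t)=\exp\big(-(\log(3t/\varepsilon))^C\big).$$

**Corollary.**

1. If all $\gcd(r_i,p-1)$ and all $\gcd(r_i-r_j,p-1)$ with $i\ne j$ are at most $(p-1)p^{-\varepsilon}$, and the $a_i\in\mathbb F_p$ are not all zero, then
$$\Big|\sum_{x\in\mathbb F_p^*}e_p(a_1x^{r_1}+\dots+a_tx^{r_t})\Big|\le4p^{1-\delta(\varepsilon,t)}.$$
2. There is an absolute $c>0$ such that every subgroup $G\le\mathbb F_p^*$ with $\log|G|\ge\log p/\exp((\log\log p)^c)$ satisfies
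$$\max_{a\ne0}\Big|\sum_{x\in G}e_p(ax)\Big|\le|G|\exp\big(-(\log p)^{1-o(1)}\big).$$
3. If $|G|\ge p^\varepsilon$ and $p\ge p_0(\varepsilon)$, every residue is a sum of $\lceil2/\delta(\varepsilon,1)\rceil$ elements of $G$.

For (1), take $h_i=g^{r_i}$ with $g$ a primitive root. For (2), take $t=1$ and $c=1/(2C)$. Part (3) follows by Fourier inversion.

The constant $C$ is effective but large, so we do not improve the numerical exponents known for particular moderate $\varepsilon$ and $t$. We also do not reach polynomial dependence on $t/\varepsilon$.

Theorem 1 follows from a "few products, many sums" theorem. Let $R=F_1\times\dots\times F_t$ be a product of finite fields of characteristic $p$. Let $\mathbb G$ be an abelian group and $\chi:\mathbb G\to R^\times$ a homomorphism. We write $gx$ for $\chi(g)x$.

Call a finite nonempty set $\Gamma\subset\mathbb G$ **$(n,Q)$-admissible** if there is an $L$ with $e^Q\le L\le p$ and $|R|\le L^n$ such that:

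* $|\Gamma\Gamma|\le L^{1/Q}|\Gamma|$;
* for each ring homomorphism $\phi:R\to\overline{\mathbb F}_p$, the map $\phi\chi$ takes each value at most $|\Gamma|/L$ times on $\Gamma$, and so does $\phi\chi/\phi'\chi$ for each other ring homomorphism $\phi'$.

**Theorem 2.** There is an absolute $C$ with the following property. Let $n\ge3$, let $Q=\exp((\log n)^C)$, and let $\Gamma$ be $(n,Q)$-admissible. Let $\mu$ be the law of $\chi(g)$ for uniform $g\in\Gamma$. Then for every integer $k\ge Q$,
$$\|\mu^{*k}\|_2^2\le|R|^{-1+1/n}.$$

For $R=\mathbb F_p$, Bourgain [B2] proved a qualitative version, and [Sh] gives $Q=2^{O(n)}$.

The heart of the paper is a rigidity theorem. Let $\mathbf H$ denote Shannon entropy and $\mathbf I$ mutual information. The Ruzsa distance is
$$d[A;B]=\mathbf H(A-B)-\tfrac12\mathbf H(A)-\tfrac12\mathbf H(B),$$
computed with independent copies. For $P\subset\{1,\dots,t\}$, let $R_P=\prod_{j\in P}F_j$. Write $x_P$ for the projection of $x$ to $R_P$, and let $U_P$ be uniform on the ideal $R_P$ of $R$.

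**Theorem 3.** There is an absolute $C_0\ge2$ such that the following holds for all large $n$. Let $\Gamma$ be $(n,\exp((\log n)^{C_0}))$-admissible. Let $X_0$ be an $R$-valued random variable with $d[gX_0;\pm g'X_0]\le D$ for all $g,g'\in\Gamma$. Then for some $P$,
$$d[X_0;U_P]\le(\log n)^{C_0}D+n^{-2}\log|R|.$$

### Method

We move from $X_0$ to a nearby distribution $Y$ that almost minimises entropic doubling, while keeping some symmetry under $\Gamma$. If the doubling becomes tiny, an elementary sum-product argument finishes the proof.

Otherwise we show that $Y$ obeys the parallelogram law of a discrete Gaussian. As a result, dilation by an integer $M$ has the same effect as adding $M^2$ independent copies. On the other hand, the congruence $(\sum z_i)^\ell\equiv\sum z_i^\ell\pmod\ell$ produces a sum $y$ of elements of $\pm\chi(\mathbb G)$ such that $My$ is a sum of far fewer than $M$ such elements. These two facts are incompatible.

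Minimising the Ruzsa distance by means of the fibring identity is the method of Gowers, Green, Manners and Tao [GGMT]. Raghavan [R] showed that such minimisers have polynomial growth in any abelian group. The use of Frobenius congruences at many primes comes from Dobrowolski [D], whose work Konyagin [Ko] applied to Gauss sums in a different way. The growth step in Section 4 follows [GK].

Besides basic entropy inequalities, we use the following standard results. The first three are in [TV].

* **Ruzsa's triangle inequality:** $|C||A-B|\le|A-C||C-B|$.
* **Plünnecke–Ruzsa:** if $|A+A|\le K|A|$, then $|iA-jA|\le K^{i+j}|A|$.
* **Balog–Szemerédi–Gowers:** a set $A$ of additive energy at least $|A|^3/K$, where $K\ge2$, contains $B$ with $|B|\ge K^{-O(1)}|A|$ and $|B+B|\le K^{O(1)}|B|$.
* **Bézout:** the number of nonsingular solutions of $k$ polynomial equations in $k$ unknowns is at most the product of the degrees.

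## 2. Conventions and entropy tools

Sections 2–7 prove Theorem 3. In them $n$ is large, $Q=\exp((\log n)^{C_0})$ and $K=L^{1/Q}\ge e$. Note that $t\le n$.

We write $\mathrm{qp}$ for any positive quantity bounded by $\exp((\log n)^{O(1)})$. Implied constants are absolute, and $C_0$ is chosen after all of them. Thus every such quantity that occurs satisfies
$$\mathrm{qp}\le K^{\mathrm{qp}}\le L^{1/4}.$$
A subset of $\mathbb G$ is **dense** if it lies in a translate of $\Gamma$ and has at least $K^{-\mathrm{qp}}|\Gamma|$ elements. We write $\Gamma^{\times k}$ for the Cartesian power.

Put
$$\sigma=\lceil16\log n\rceil,\qquad b=3\sigma^3,\qquad r=4\sigma^3.$$
Let $M=e^{O(\sigma\log\sigma)}$ be the product of the first $\sigma$ primes. Put
$$k_1=\big\lceil8^\sigma M/\lceil\sigma/4\rceil!\big\rceil,\qquad k_2=2^{\sigma^3},\qquad \gamma=1/\lceil n^{C_1}\rceil,\qquad\eta=r^{-C_2}.$$
The absolute constants $C_1$ and $C_2$ are fixed in Sections 7 and 6 respectively.

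### Families

A **family** $A$ is a random probability measure on $R^k$, called its **draw**, together with a sample from that measure. The draw takes finitely many values. A fixed measure is a family with a constant draw.

All entropies are conditional on the draws. Independent copies have independent draws. Summands are independent unless they are given as functions of the same sample. We write $A^{(s)}$ for the sum of $s$ independent copies of $A$. The family $(A\mid W)$ is obtained by conditioning the draw on the sampled value of $W$.

A family is **symmetric** if the draws of $A$ and $-A$ have the same law. For such families the sign in $d[A;B]$ is immaterial. We put $d(A)=d[A;A]$.

The usual entropy inequalities hold for families, by averaging over draws. In particular $d$ satisfies the triangle inequality, and
$$|\mathbf H(A)-\mathbf H(B)|\le2d[A;B],\qquad d[(A\mid W);B]\le d[A;B]+\tfrac12\mathbf I(A:W).\tag{2.1}$$
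For independent symmetric $T,T'$ and a linear map $\pi$, the chain rule gives the fibring identity [GGMT]:
$$d[T;T']=d[\pi T;\pi T']+d[(T\mid\pi T);(T'\mid\pi T')]+\mathbf I(T+T':\pi T\mid\pi T+\pi T').\tag{2.2}$$

For independent $A$ and $Z$, put
$$J_Z(A)=\mathbf H(Z+A)-\mathbf H(Z)=\mathbf I(A:Z+A).$$
We use four properties.

* **(J1)** $J_{Z+Z'}(A)\le J_Z(A)$. Hence $J_Z(\sum A_i)\le\sum J_Z(A_i)$ for independent $A_i$, and $\mathbf H(A^{(s)})$ is concave in $s$.
* **(J2)** Suppose the $A_i$ are arbitrarily dependent, and the $Z_i$ are independent of each other and of $(A_i)$. Then $J_{\sum Z_i}(\sum A_i)\le\sum J_{Z_i}(A_i)$.
* **(J3)** $J_Z(A)\le J_Z(Z')+J_{Z'}(A)$.
* **(J4)** $J_{\pi Z}(\pi A)\le J_Z(A)$ for any additive homomorphism $\pi$.

Properties (J1) and (J4) follow from data processing. In (J2) the left side is at most $\mathbf I((A_i):(A_i+Z_i))$, which is at most the right side. Property (J3) follows from $\mathbf H(Z+A)\le\mathbf H(Z+Z'+A)$ and (J1).

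For $x\in R$, put $\ell_A(x)=J_A(xA')$, where $A'$ is an independent copy of $A$. Applying (J3) with $Z'=xA$ and with $Z'=A^{(2)}$, and then the other properties, gives
$$\ell_A(xy)\le\ell_A(x)+\ell_A(y),\qquad\ell_A(x+y)\le\ell_A(x)+\ell_A(y)+2\ell_A(1).\tag{2.3}$$

### Width

A family has **width $q$** if its draw $\mu$ can be coupled with a uniform tuple $(g_1,\dots,g_q)\in\Gamma^{\times q}$ so that the conditional law of $g_1^{-1}\mu$, given the tuple, depends only on the ratios $g_i/g_1$.

Widths add under independent products. Linear maps and conditioning on linear forms preserve width, because they commute with dilations. All these operations preserve symmetry.

**Lemma 2.1.** Suppose the draw of a family of width $\mathrm{qp}$ lies in a set $\mathcal E$ with probability at least $1/\mathrm{qp}$. Then there are $\mu_0\in\mathcal E$ and a dense set $\Delta\ni1$ such that $g\mu_0\in\mathcal E$ for all $g\in\Delta$.

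*Proof.* Let the width be $q$ and the probability be $\beta$. The vector $v$ of ratios takes at most $(K^2|\Gamma|)^{q-1}$ values. Let $\mathcal P_v$ be the corresponding law of $g_1^{-1}\mu$. Then
$$\beta|\Gamma|^q\le\sum_v\mathbb E_{\mu'\sim\mathcal P_v}\#\{g\in\Gamma:g\mu'\in\mathcal E\}.$$
So for some $\mu'$ there are at least $\beta K^{-2q}|\Gamma|$ such $g$. Take $\mu_0=g_0\mu'$ for one of them, and translate the set by $g_0^{-1}$. ∎

## 3. Short sums divisible by many primes

**Lemma 3.1.** Let $\Gamma_1,\Gamma_2$ be dense. There are a partition $\{1,\dots,t\}=P_1\sqcup\dots\sqcup P_\sigma$, with empty parts allowed, and elements $x_\lambda,y_\lambda\in R$ for $1\le\lambda\le\sigma$, with the following properties. Here $P_{\ge\lambda}$ and $P_{>\lambda}$ denote the corresponding unions of parts.

1. $x_\lambda$ is a sum of at most $k_1$ elements of $\pm\chi(\Gamma_1\Gamma_2)$, and $y_\lambda$ is a sum of at most $k_2$.
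2. $x_\lambda=My_\lambda$ in every coordinate of $P_{\ge\lambda}$.
3. $y_\lambda$ is nonzero in every coordinate of $P_\lambda$ and zero in every coordinate of $P_{>\lambda}$.

*Proof.* Let $k=2^\sigma$, the number of divisors of $M$. Put $\Theta_m(z)=z_1^m+\dots+z_k^m$. For $m\mid M$ and a prime $\ell\mid m$, we have
$$\Theta_{m/\ell}^{\,\ell}=\Theta_m+\ell f_{m,\ell},\tag{3.1}$$
where $f_{m,\ell}$ is a sum of at most $k^\ell$ monomials, counted with multiplicity. Let $\mathcal M$ be the set of all monomials occurring in these identities. Their number and their degrees are $\mathrm{qp}$.

*Step 1: placing the monomials.* By averaging, $\Delta=\Gamma_1\cap c\Gamma_2^{-1}$ is dense for some $c\in\Gamma_1\Gamma_2$. Then $c\Delta\Delta^{-1}\subset\Gamma_1\Gamma_2$.

For each $\mathfrak m\in\mathcal M$, independently choose $c_{\mathfrak m}$ uniformly in the product set $\Gamma^{\deg\mathfrak m}\Delta^{-1}$. Fix $\mathbf a\in\Gamma^{\times k}$. By Plünnecke–Ruzsa, the probability that $\mathfrak m(\mathbf a)\in c_{\mathfrak m}\Delta$ for all $\mathfrak m$ is at least $K^{-\mathrm{qp}}$. So for some choice of the $c_{\mathfrak m}$, the set $\mathcal T$ of such tuples has density at least $L^{-1/4}$ in $\Gamma^{\times k}$.

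Fix $\mathbf a^0\in\mathcal T$, and attach to each tuple $\mathbf a$ the vector $z=(\chi(a_i/a_i^0))_{i\le k}$. Then
$$\chi(c)\,\mathfrak m(z)\in\chi(\Gamma_1\Gamma_2)\qquad(\mathbf a\in\mathcal T,\ \mathfrak m\in\mathcal M).\tag{3.2}$$

*Step 2: a partial collision.* Since $p>M$, the Jacobian determinant of $(\Theta_m)_{m\mid M}$ is a nonzero polynomial. Its degree in each variable is less than $M$. For uniform $\mathbf a$, the $j$-th coordinates of $z_1,\dots,z_k$ are independent, with atoms at most $1/L$. By the Schwartz–Zippel argument, the determinant vanishes in some coordinate with probability at most $tkM/L$. Discard these tuples from $\mathcal T$.

Let $\omega(m)$ be the number of prime factors of $m$. By Hoeffding's inequality, at most $ke^{-\sigma/8}\le k/n^2$ divisors of $M$ have $\omega(m)\le\sigma/4$. Since $|R|\le L^n$, there is a subset $\mathcal T'\subset\mathcal T$, of density at least $L^{-1-k/n}$ in $\Gamma^{\times k}$, on which all these $\Theta_m$ are constant.

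Fix $\mathbf a\in\mathcal T'$ and a coordinate $j$. By Bézout, the tuples of $\mathcal T'$ that agree with $\mathbf a$ in the $j$-th coordinate of every $\Theta_m$ have density at most $(M/L)^k$. Now $t(M/L)^k<L^{-1-k/n}$. So there is $\mathbf a'\in\mathcal T'$ for which the differences
$$w_m=\Theta_m(z)-\Theta_m(z')$$
do not all vanish in any one coordinate.

Put $j$ in $P_\lambda$ if $\lambda$ is the least value of $\omega(m)$ with $(w_m)_j\ne0$. Then $P_\lambda$ is empty for $\lambda\le\sigma/4$. When $P_\lambda$ is empty, take $x_\lambda=y_\lambda=0$.

*Step 3: division.* Let $\omega(m)=\lambda$ and $\ell\mid m$. On $P_{\ge\lambda}$ we have $w_{m/\ell}=0$, so (3.1) gives
$$w_m/\ell=f_{m,\ell}(z')-f_{m,\ell}(z)\quad\text{on }P_{\ge\lambda}.$$
By partial fractions, $1/m=\sum_{\ell\mid m}n_\ell/\ell$ with integers $|n_\ell|\le\sigma\ell$. Put
$$v_m=\sum_{\ell\mid m}n_\ell\big(f_{m,\ell}(z')-f_{m,\ell}(z)\big).$$
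Then $v_m=w_m/m$ on $P_{\ge\lambda}$.

Choose $b_m\in\{0,\dots,t\}$ so that $\sum_{\omega(m)=\lambda}b_mw_m/m$ is nonzero throughout $P_\lambda$. This is possible because a random choice fails in a given coordinate with probability at most $1/(t+1)$. Set
$$y_\lambda=\chi(c)\sum_{\omega(m)=\lambda}b_mv_m,\qquad x_\lambda=\chi(c)\sum_{\omega(m)=\lambda}b_m\frac Mm w_m.$$
Properties (2) and (3) hold. By (3.2), $y_\lambda$ has $\exp(O(\sigma^2\log\sigma))\le k_2$ terms of the required form. Since $m\ge\lambda!$, the element $x_\lambda$ has at most $2tk^2M/\lambda!\le k_1$ terms. ∎

## 4. Rigidity with a polynomial loss

**Lemma 4.1.** Let $A$ be an $R$-valued random variable, and let $\Delta\ni1$ be dense. Suppose $d[A;\pm gA]\le\tau$ for all $g\in\Delta$. Then for some $P$,
$$d[A;U_P]\le n^{O(1)}(\tau+\log\log|R|).$$
The exponent does not depend on $C_0,C_1,C_2$.

*Proof.* Let $S=\chi(\Delta)$. By admissibility, each projection $S_j$ has at least $L^{1/2}$ elements, and distinct homomorphisms $R\to\overline{\mathbb F}_p$ differ on $S$. In particular $S_j$ generates $F_j$.

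Call an element of $R$ *short* if it is given by a formula of length $n^{O(1)}$ in elements of $S$ and the operations $+,-,\times$. We first show that every element is short.

Let $S_j\subset B\subset F_j$, and let $\mathcal Q$ be the set of quotients $(b_1-b_2)/(b_3-b_4)$ with $b_i\in B$ and $b_3\ne b_4$.

* If $\mathcal Q=F_j$, average the additive energy of $B$ and $\xi B$ over $\xi$. This gives $\xi\in\mathcal Q$ with $|B+\xi B|\ge\frac12\min(|B|^2,|F_j|)$.
* Otherwise there is a $\xi\in(\mathcal Q+1)\cup S_j\mathcal Q$ outside $\mathcal Q$. For if not, $\mathcal Q$ would be invariant under adding any product of elements of $S_j$. For this $\xi$ we have $|B+\xi B|=|B|^2$.

After clearing denominators, formulas of bounded length in $B$ therefore take at least $\frac12\min(|B|^2,|F_j|)$ values. Iterating $O(\log n)$ times gives more than half of $F_j$, and one further addition gives all of it. So for each $c\in F_j$ there is a short element $f_j(c)\in R$ with $j$-th coordinate $c$.

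Let $i\ne j$. The short elements
$$f_i(c+c')-f_i(c)-f_i(c'),\qquad f_i(cc')-f_i(c)f_i(c'),\qquad f_i(s_i)-s\quad(s\in S)$$
vanish in coordinate $i$. If they all vanished in coordinate $j$, then $c\mapsto f_i(c)_j$ would be a field embedding taking $s_i$ to $s_j$ for every $s\in S$. Two distinct homomorphisms would then agree on $S$. So one of these elements, say $z_{ij}$, is nonzero in coordinate $j$. The elements $f_j(c)\prod_{i\ne j}z_{ij}$ fill the ideal $F_j$. Hence every element of $R$ is short.

By (2.3), it follows that $\ell_A(x)\le\tau_1:=n^{O(1)}\tau$ for all $x\in R$. Taking $x$ to be the $j$-th idempotent shows that the mutual information between $A_j$ and the other coordinates is at most $\tau_1$. Thus
$$\mathbf H(A)\ge\sum_j\mathbf H(A_j)-t\tau_1.\tag{4.1}$$

By (J4), $d[A_j;xA_j]\le\tau_1$ for all $x\in F_j^*$. Let $p_j$ be the mass function of $A_j$, and let $W=\lfloor-\log p_j(A_j)\rfloor$. This nonnegative integer has mean at most $\log|R|$, so $\mathbf H(W)\ll\log\log|R|$. By (2.1), some conditioned variable $V=(A_j\mid W=w)$ satisfies
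$$d[V;A_j]\le\tau_2:=\tau_1+O(\log\log|R|).$$

The atoms of $V$ agree up to a factor $e$. So the collision probability of $V-xV'$, averaged over $x\ne0$, is at most $e^{2-2\mathbf H(V)}+1/(|F_j|-1)$. Since $d[V;xV]\le3\tau_2$, we get
$$\min(2\mathbf H(V),\log|F_j|)\le\mathbf H(V)+O(\tau_2).$$
Hence $\mathbf H(A_j)$ is within $O(\tau_2)$ of either $0$ or $\log|F_j|$. Let $P$ be the set of $j$ of the second kind. The lemma follows from (4.1) and the identity
$$d[A;U_P]=\mathbf H(A_{P^c})+\tfrac12\log|R_P|-\tfrac12\mathbf H(A).\tag{4.2}$$
∎

## 5. A local minimiser

Let $X$ be the family whose draw is the law of $\pm gX_0$, with the sign and $g\in\Gamma$ uniform. It is symmetric, has width $1$, and satisfies $d(X)\le D$.

**Proposition 5.1.** There is a symmetric family $Y$ on $R$, of width $q=\mathrm{qp}$, with $d[Y;X]\le(\log n)^{O(1)}D$ and the following property. Write $d=d(Y)$. Either $d\le\gamma\log|R|$, or both of the following hold.

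* **(a)** Every symmetric family $A$ on $R$ of width at most $2^{1/\eta}q$ with $d[A;Y]\le d/\eta$ satisfies $d(A)\ge(1-\eta)d$.
* **(b)** $|d(Y^{(2^j)})-d|\le\eta d$ for $0\le j\le r$.

*Proof.* For symmetric $A$, let $\Phi_j(A)=\mathbf H(A^{(2^j)})-\mathbf H(A)$. By (J1),
$$d(A)=\Phi_1(A)\le\Phi_j(A)\le2^jd(A).$$
Put $\kappa=\eta/(4r^2)$ and
$$\Psi(A)=(1-r\kappa)\log d(A)+\kappa\sum_{j=1}^r\log\Phi_j(A),$$
with $\log0=-\infty$. Then $\log d(A)\le\Psi(A)\le\log d(A)+\kappa r^2$.

Start with $Y=X$. Suppose that $d(Y)>\gamma\log|R|$, and that some $A$ meeting the width and distance conditions in (a) has $\Psi(A)\le\Psi(Y)-\kappa^3$. Replace $Y$ by $A$, and repeat.

Since $d(X)\le\log|R|$, this stops after $O(\kappa^{-3}\log(1/\gamma))=(\log n)^{O(1)}$ steps. Throughout, $d(Y)\le e^{\Psi(X)}\le3D$. The bounds on width and distance follow.

Suppose we stop with $d>\gamma\log|R|$. For $A$ as in (a), we have $\log d(A)\ge\log d-\kappa^3-\kappa r^2$. This proves (a).

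For (b), put $Y^+=Y_1+Y_2$ and $Y^-=(Y_1\mid Y_1+Y_2)$, where $Y_1,Y_2$ are independent copies of $Y$. Both families are within distance $2d$ of $Y$. Apply the chain rule to a sum of $2^j$ copies of $(Y_1,Y_2)$, and then condition on each copy of $Y_1+Y_2$ separately. Since $\mathbf H(Y^+)+\mathbf H(Y^-)=2\mathbf H(Y)$, this gives
$$\Phi_j(Y^+)+\Phi_j(Y^-)\le2\Phi_j(Y).$$
Write $d_j=d(Y^{(2^j)})$. Then $\Phi_j(Y^+)=\Phi_j(Y)+d_j-d$, and therefore
$$\Phi_j(Y^+)\Phi_j(Y^-)\le\Phi_j(Y)^2-(d_j-d)^2.$$
Consequently, for each $1\le j\le r$,
$$-2\kappa^3\le\Psi(Y^+)+\Psi(Y^-)-2\Psi(Y)\le-\kappa(d_j-d)^2/\Phi_j(Y)^2.$$
Thus $|d_j-d|\le2\kappa(d_0+\dots+d_{j-1})$, and (b) follows by induction. ∎

## 6. The parallelogram law

In this section $Y$ satisfies (a) and (b), and $d>0$. We measure entropy in units of $d$, so that $d=1$, and we put $d_*=1-\eta$. Implied constants here do not depend on $C_2$.

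Call a symmetric family $A$ on $R$ **tame** if it has width $2^{r^{O(1)}}q$ and $d[A;Y]\le r^{O(1)}$. The following families are tame:

* $Y^{(s)}$ for $s\le2^r$, by (b);
* sums of $r^{O(1)}$ independent tame families, by (J1) and (2.1);
* $aA$, for tame $A$ and an integer $1\le a\le2^r$, because (2.3) and binary expansion give $\ell_Y(a)\ll r$;
* $(A\mid A+B)$, for independent tame $A,B$, by (2.1).

These operations will be nested only to bounded depth. We may therefore fix $C_2\ge110$ so large that (a) applies to every tame family below.

Define the **excess** by $\operatorname{ex}(A,B)=d[A;B]-d_*$, and put $\operatorname{ex}(A)=\operatorname{ex}(A,A)$. Define $A^\pm$ as in Section 5.

**Lemma 6.1.** For tame families,
$$\operatorname{ex}(A,B)\ge0,\qquad\operatorname{ex}(A+B,A'+B')\le\operatorname{ex}(A,A')+\operatorname{ex}(B,B').\tag{6.1}$$
If $A_1,\dots,A_4$ are independent copies of $A$ with sum $S$, then
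$$\operatorname{ex}(A^+)+\operatorname{ex}(A^-)+\mathbf I(A_1+A_2:A_1+A_3\mid S)=2\operatorname{ex}(A).\tag{6.2}$$

*Proof.* Use (2.2) with $\pi(x,y)=x+y$. The family $(B\mid A+B)$ is a translate of $-(A\mid A+B)$. So the pairs $(A,B)$ and $(B,A)$ give
$$2d[A;B]\ge d(A+B)+d((A\mid A+B))\ge2d_*.$$
The pairs $(A,B)$ and $(A',B')$ then give the second inequality. The pairs $(A_1,A_2)$ and $(A_3,A_4)$ give (6.2). ∎

The next lemma says that families at nearly minimal distance have nearly equal entropy.

**Lemma 6.2.** Let $r^{-100}\le\epsilon\le1$. If $A,B$ are tame and $\operatorname{ex}(A),\operatorname{ex}(B),\operatorname{ex}(A,B)\ll\epsilon$, then $|\mathbf H(A)-\mathbf H(B)|\ll\epsilon^{1/5}$.

*Proof.* Let $N\asymp\epsilon^{-1/5}$ be a power of two. For a nonzero pair $u=(i,j)$ of nonnegative integers, put $|u|=i+j$ and $G(u)=\mathbf H(A^{(i)}+B^{(j)})$. For $|u|,|v|\le4N$, put
$$f(u,v)=G(u+v)-\tfrac12G(u)-\tfrac12G(v)-d_*.$$
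By (6.1), we always have $f(u,v)\ge0$, and $f(u,v)\ll N\epsilon$ when $|u|=|v|$.

Compare $f(u+(1,-1),u-(1,-1))$ with $f(u,u)$. This shows that the second differences of $G$ along $|u|=m$ are $O(N\epsilon)$. So for $m\le4N$,
$$G(i,m-i)=G(0,m)+iD_m+O(N^3\epsilon),\qquad D_m=\frac{G(m,0)-G(0,m)}m.\tag{6.3}$$
Also $G(2u)=G(u)+d_*+O(|u|\epsilon)$. Hence both $ND_N$ and $2ND_{2N}$ equal $D_1+O(N\epsilon)$, and
$$D_1=2N(D_N-D_{2N})+O(N\epsilon).\tag{6.4}$$

For $N\le m<2N$, consider $\varphi(i,j)=f((i,m-i),(j,m+1-j))$. By (6.3),
$$\varphi(i,j)=\varphi(0,0)+i(D_{2m+1}-\tfrac12D_m)+j(D_{2m+1}-\tfrac12D_{m+1})+O(N^3\epsilon).$$
Let $c_m=\varphi(0,0)+\varphi(m,m+1)$. The other two corner values are nonnegative and have sum $c_m+O(N^3\epsilon)$. Both slopes are therefore $O((c_m+N^3\epsilon)/N)$, and
$$|D_{m+1}-D_m|\ll(c_m+N^3\epsilon)/N.\tag{6.5}$$

The increments $g_j=G(j+1,0)-G(j,0)$ are nonnegative and nonincreasing. They satisfy $g_{2N}\le(G(2N,0)-G(N,0))/N\ll1/N$. The doubling relation gives
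$$\varphi(m,m+1)=\tfrac12(g_{2m}-g_{2m+1})+O(N\epsilon).$$
The same statements hold for $\varphi(0,0)$, with $B$ in place of $A$. Thus $\sum_{N\le m<2N}c_m\ll1/N+N^2\epsilon$.

Summing (6.5) and using (6.4), we get $|D_1|\ll1/N+N^4\epsilon$. Since $D_1=\mathbf H(A)-\mathbf H(B)$, this is the claim. ∎

We can now replace nearly independent summands by independent ones.

**Lemma 6.3.** Let $r^{-100}\le\epsilon\le1$. Let $(U,V)$ be a symmetric family on $R^2$ of width $2^{r^{O(1)}}q$, with tame marginals. Suppose that
$$\mathbf I(U:V),\ \operatorname{ex}(U),\ \operatorname{ex}(V)\ll\epsilon.$$
Let $\tilde U,\tilde V$ be independent copies of the marginals. Let $E$ be either zero or an independent tame family with $\operatorname{ex}(E)\ll\epsilon$. Then
$$\mathbf H(E+U+V)=\mathbf H(E+\tilde U+\tilde V)+O(\epsilon^{1/5}).$$

*Proof.* By (J2), $\mathbf H(Y+U+V)\le\mathbf H(Y^{(2)})+J_Y(U)+J_Y(V)$. Also $\mathbf H(U+V)\ge\mathbf H(U\mid V)$. So $U+V$ is tame. Since $\mathbf I(U:U+V)=\mathbf H(U+V)-\mathbf H(V\mid U)$, the family $(U\mid U+V)$ is tame as well.

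Let each of $T,T'$ be either $(U,V)$ or $(\tilde U,\tilde V)$. Then
$$\mathbf H(T+T')\le\mathbf H(U^{(2)})+\mathbf H(V^{(2)}),$$
while $\mathbf H(T)$ and $\mathbf H(T')$ are at least $\mathbf H(U)+\mathbf H(V)-O(\epsilon)$. Hence $d[T;T']\le2d_*+O(\epsilon)$.

Apply (2.2) with $\pi(x,y)=x+y$. The fibres are at distance at least $d_*$, so $\operatorname{ex}(\pi T,\pi T')\ll\epsilon$. Add $E$ using (6.1), and apply Lemma 6.2. ∎

An **expression** is a sum of $O(r)$ independent terms $aY^{(s)}$, with integers $1\le a,s\le2^r$. Excess is unchanged by dilation. So (b), binary expansion and (6.1) show that each nonempty expression has excess $O(r^2\eta)\ll r^{-100}$.

**Lemma 6.4 (parallelogram law).** Let $E$ be an expression, possibly empty. Let $A=Y^{(s)}$, where $1\le s,v,w\le2^r$ are integers. With all summands independent,
$$\mathbf H\big(E+(v+w)A+(v-w)A+vA^{(2)}\big)=\mathbf H\big(E+vA^{(4)}+wA^{(2)}\big)+O(r^{-4}).$$

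*Proof.* Let $S=A_1+\dots+A_4$, and consider
$$(U,V)=\big((A_1+A_2,\,-A_1-A_3)\mid S\big).$$
Both marginals are copies of $B=(A^+)^-$. By (6.2), applied to $A$ and to $A^+$, the quantities $\mathbf I(U:V)$, $\operatorname{ex}(A^+)$ and $\operatorname{ex}(B)$ are $O(r^{-100})$. Lemma 6.3 gives
$$\mathbf H(A_2-A_3\mid S)=\mathbf H(B^{(2)})+O(r^{-20}).$$
On the other hand,
$$\mathbf H(B^{(2)})=\mathbf H(A^+)-d(A^+)+d(B)=\mathbf H(A_2-A_3)+O(r^{-100}).$$
Hence $\mathbf I(S:A_2-A_3)\ll r^{-20}$. Apply Lemma 6.3 again, to the pair $(vS,\,w(A_2-A_3))$ with $\epsilon=r^{-20}$. ∎

Let $\mathcal S$ be the set of positive integers of the form $\lfloor M/2^i\rfloor$ or $\lceil M/2^i\rceil$ with $i\ge0$. It has $O(\log M)$ elements. With each $a\ge2$ it contains $\lfloor a/2\rfloor$ and $\lceil a/2\rceil$.

**Proposition 6.5.** Put $A=Y^{(2^b)}$ and $B=Y^{(M^2)}+\sum_{a\in\mathcal S}aY^{(2)}$. Then
$$\mathbf H(MA+B)\ge\mathbf H(Y^{(2^bM^2)})-d.$$

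*Proof.* Write $\sum_a s_a[a]$ for the expression $\sum_a aY^{(s_a)}$, ignoring $[0]$. Call $\sum s_aa^2$ its *mass*.

Let $a\in\mathcal S$ with $a\ge2$, and put $v=\lceil a/2\rceil$ and $w=\lfloor a/2\rfloor$. Consider the mass-preserving move
$$s[a]+s[v-w]\ \longrightarrow\ 2s[v]+2s[w].\tag{6.6}$$
By Lemma 6.4, it changes the entropy by $O(r^{-4})$ if a further $2s[v]$ is present. If only a further $2[v]$ is present, perform the move in portions $1,2,4,\dots$, truncating the last. Each portion creates enough copies of $[v]$ for the next. The total change is then $O(r^{-3})$.

The reserve $\sum_{a\in\mathcal S}2[a]$ in $B$ thus makes every move (6.6) available, and the reserve is never used up. Our total mass is less than $2^r$, so all multiplicities stay in range.

We can turn $s[M]+M^2s[1]$ into $2M^2s[1]$ as follows. Run through the $a\in\mathcal S\setminus\{1\}$ in decreasing order, and remove all copies of $[a]$ from this part of the expression by (6.6). At step $a$ there are at most $2M^2s/a^2$ of them. Copies of $[1]$ are consumed only when $a$ is odd, and
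$$2M^2s\sum_{a\ge3\text{ odd}}a^{-2}<M^2s,$$
so we never run out.

Do this for $s=1,2,\dots,2^{b-1}$ in turn. It converts $(2^b-1)[M]+M^2[1]$ into $2^bM^2[1]$. The total entropy change is $O(b|\mathcal S|r^{-3})$, which is less than $1$ for large $n$. Finally, discarding the remaining independent summands cannot increase entropy. ∎

## 7. Proof of Theorem 3

We return to ordinary units. Let $Y$ be given by Proposition 5.1.

### The case $d>\gamma\log|R|$ is impossible

By (b) and concavity, $J_{Y^{(s)}}(Y)\le8d/s$ for $s\le2^r$. Take $A,B$ from Proposition 6.5, and put
$$Z_1=Y^{(2^bk_1/\gamma)},\qquad Z_2=Y^{(M^6k_2/\gamma)},\qquad Z=Y^{(2^bk_1^2/\gamma)}.$$
All three multiplicities are at most $2^r$.

The family $B$ is a sum of at most $M^3$ possibly dependent copies of $Y$. Also $M^6k_2^2\le2^b$. So (J1) and (J2) give
$$k_1J_{Z_1}(\pm A),\ k_2J_{Z_2}(\pm B)\le8\gamma d,\qquad k_1J_Z(Z_1),\ k_2J_Z(Z_2)\le8d.$$

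By Markov's inequality, a draw $(\zeta_1,\zeta_2)$ of $(Z_1,Z_2)$ satisfies all these bounds, with $8$ replaced by $100$, with probability at least $1/2$. Lemma 2.1 gives such a draw and a dense set $\Gamma_2$ with
$$J_Z(g\zeta_i)\ll d/k_i\qquad(g\in\Gamma_2,\ i=1,2).\tag{7.1}$$

Fix this draw. Entropies lie between $0$ and $\log|R|$. So with probability at least $d/\log|R|>\gamma$, a draw $(\alpha,\beta)$ of $(A,B)$ satisfies
$$\mathbf H(M\alpha+\beta)\ge\mathbf H(MA+B)-d.\tag{7.2}$$
By Markov's inequality, $k_1J_{\zeta_1}(\pm\alpha)$ and $k_2J_{\zeta_2}(\pm\beta)$ are $O(d)$ outside an event of probability $\gamma/2$. Lemma 2.1 now gives a pair $(\alpha,\beta)$ satisfying (7.2) and a dense set $\Gamma_1$ with
$$J_{\zeta_1}(\pm g\alpha)\ll d/k_1,\qquad J_{\zeta_2}(\pm g\beta)\ll d/k_2\qquad(g\in\Gamma_1).\tag{7.3}$$

From now on $\alpha$ and $\beta$ also denote independent samples of these fixed measures. Let $x=\sum_i\pm\chi(g_ig_i')$ have at most $k_1$ terms, with $g_i\in\Gamma_1$ and $g_i'\in\Gamma_2$. Apply (J3), taking $Z'$ to be the sum of independent samples of the measures $g_i'\zeta_1$. Then (J1), (J2), (7.1) and (7.3) give
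$$J_Z(x\alpha)\le\sum_iJ_Z(g_i'\zeta_1)+\sum_iJ_{\zeta_1}(\pm g_i\alpha)\ll d.$$
In the same way, $J_Z(y\beta)\ll d$ for such sums $y$ with at most $k_2$ terms.

Take $P_\lambda,x_\lambda,y_\lambda$ from Lemma 3.1, and put $W=M\alpha+\beta$. By (J1), $J_Z(x_\lambda\alpha+y_\lambda\beta)\ll d$. On $P_{\ge\lambda}$ the variable $x_\lambda\alpha+y_\lambda\beta$ equals $y_\lambda W$. This vanishes on $P_{>\lambda}$ and determines $W_{P_\lambda}$. By the chain rule and (J4),
$$\mathbf H(Z_{P_{>\lambda}})+\mathbf H(W_{P_\lambda})\le\mathbf H\big((Z+y_\lambda W)_{P_{\ge\lambda}}\big)\le\mathbf H(Z_{P_{\ge\lambda}})+O(d).$$
Summing over $\lambda$ gives
$$\mathbf H(W)\le\mathbf H(Z)+O(\sigma d).$$

However, (7.2), Proposition 6.5 and (b) give
$$\mathbf H(W)\ge\mathbf H(Y^{(2^bM^2)})-2d\ge\mathbf H(Z)+\frac d2\log_2\frac{\gamma M^2}{k_1^2}-O(d).$$
By the definition of $k_1$, we have $\log(\gamma M^2/k_1^2)\ge\frac12\sigma\log\sigma-O(\sigma)$. The two bounds contradict each other for large $n$.

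### Conclusion

We therefore have $d\le\gamma\log|R|$. With probability at least $1/2$, a draw $\mu$ of $Y$ satisfies
$$d[\mu;Y]\le4d,\qquad d[\mu;X]\le4d[Y;X].$$
By Lemma 2.1, the symmetry of $Y$ and the triangle inequality, some such $\mu$ has $d[\mu;\pm g\mu]\le8d$ for all $g$ in a dense set containing $1$. Lemma 4.1 gives a set $P$ with
$$d[\mu;U_P]\le n^{O(1)}(\gamma\log|R|+\log\log|R|)\le n^{-2}\log|R|.$$
Here we fix $C_1$ large enough and use $\log|R|\ge Q$. Since ideals are invariant under dilation,
$$d[X_0;U_P]=d[X;U_P]\le(\log n)^{O(1)}D+n^{-2}\log|R|.$$
This proves Theorem 3. ∎

## 8. Proofs of Theorems 2 and 1

We need the standard form of Balog–Szemerédi–Gowers for measures.

**Lemma 8.1.** Let $D\ge1$. Let $\nu$ be a probability measure on $R$ with $\|\nu*\nu\|_2^2\ge e^{-D}\|\nu\|_2^2$. Then there is a set $B$ with $\nu(B)\ge e^{-O(D)}$ and $|4B-4B|\le e^{O(D)}\|\nu\|_2^{-2}$.

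*Proof.* Put $c=\|\nu\|_2^2$ and $\Lambda=8e^{D/2}$. The part of $\nu$ where $\nu>\Lambda c$ has $\ell^1$ norm at most $1/\Lambda$. The part where $\nu<c/\Lambda^2$ has $\ell^2$ norm at most $\sqrt c/\Lambda$. By Young's inequality, the remaining part $\nu'$ satisfies $\|\nu'*\nu'\|_2\ge\frac12e^{-D/2}\sqrt c$.

The support of $\nu'$ thus has size at most $\Lambda^2/c$ and additive energy at least $e^{-O(D)}c^{-3}$. Apply Balog–Szemerédi–Gowers and then Plünnecke–Ruzsa. ∎

### Proof of Theorem 2

By enlarging $C$, we may assume that $n$ is large. Let $\mu_P$ be the projection of $\mu$ to $R_P$, and put
$$\rho(m)=\min_{P\ne\emptyset}\frac{-\log\|\mu_P^{*m}\|_2^2}{\log|R_P|}.$$
This is nondecreasing in $m$, and $\rho(1)\ge1/n$ by admissibility. Put
$$Q_0=\exp((\log2n)^{C_0}),\qquad w=\lceil n^2Q_0\rceil,\qquad\theta=(\log2n)^{-C_0-1}.$$

**Claim.** If $mw\le Q$ and $\rho=\rho(m)\le1-1/n$, then $\rho(2wm)\ge\rho+\theta\min(\rho,1-\rho)$.

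Granting the claim, $O(\theta^{-1}\log n)$ iterations give $\rho(m)\ge1-1/n$ with $m=(2w)^{O(\theta^{-1}\log n)}$. This proves the theorem for large $n$, with $C=2C_0+3$.

Suppose the claim fails. Replace $R$ by a factor $R_P$ attaining the minimum in $\rho(2wm)$. This preserves admissibility. Put
$$\xi=\min(\rho,1-\rho),\qquad u=\rho\log|R|,\qquad D=\theta\xi\log|R|,\qquad\nu=\mu^{*m}.$$
Then $D\ge\theta n^{-1}\log L\ge\log w$, and
$$e^{-u-D}\le\|\nu^{*2w}\|_2^2\le\|\nu^{*w}\|_2^2\le\|\nu\|_2^2\le e^{-u}.$$

*Step 1: a structured set of large measure.* Apply Lemma 8.1 to $\nu^{*w}$. It gives a set $B$ with $|4B-4B|\le e^{u+O(D)}$ and $\nu^{*w}(B)\ge2w\tau$, where $\tau=e^{-O(D)}$. Let
$$E=\{x:\nu(x+B-B)\ge\tau\}.$$
A maximal disjoint collection of sets $x+B-B$ with $x\in E$ has at most $1/\tau$ members. So $E$ is covered by $1/\tau$ translates of $2B-2B$, and
$$|E\pm E|\le e^{u+O(D)}.$$

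A translate of $B$ that is not contained in $E$ has measure less than $\tau$. Conditioning on all summands but one therefore gives $\nu^{*w}(B)\le\nu(E)^w+w\tau$. Hence
$$\nu(E)\ge e^{-O(D/w)}\ge L^{-O(n/w)}.$$

*Step 2: many dilates overlap.* Put $\beta=\frac12\nu(E)^2L^{-m/Q}$. Then $\beta\ge L^{-1/(4Q_0)}\ge e^{-D}$.

Let $\mathcal E$ be the set of tuples $\mathbf a\in\Gamma^{\times m}$ with $\sum\chi(a_i)\in E$. For $g\in\Gamma$, the sets $g\mathcal E$ lie in $(\Gamma\Gamma)^{\times m}$. By Cauchy–Schwarz, their average pairwise intersection is at least $2\beta|\Gamma|^m$. So there are $g_0\in\Gamma$ and $\Gamma'\subset\Gamma$, with $|\Gamma'|\ge\beta|\Gamma|$, such that
$$\nu(E\cap g_0^{-1}gE)\ge\beta\qquad(g\in\Gamma').$$
Since $\|\nu\|_2^2\le e^{-u}$, we get $|g_0E\cap gE|\ge\beta^2e^u$. Ruzsa's triangle inequality, with $C=g_0E\cap gE$, yields
$$|gE\pm g_0E|\le e^{u+O(D)}\qquad(g\in\Gamma').\tag{8.1}$$

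*Step 3: rigidity.* Let $X_0$ have the law $\nu$ conditioned on $E$. Shannon entropy is at least collision entropy. So for every $P$,
$$\mathbf H((X_0)_P)\ge\rho\log|R_P|-O(D),\qquad\mathbf H(X_0)\le u+O(D).\tag{8.2}$$
By (8.1), (8.2) and the triangle inequality, $d[gX_0;\pm g'X_0]\ll D$ for all $g,g'\in\Gamma'$.

The set $\Gamma'$ is $(2n,Q_0)$-admissible, with $L^{1/2}$ in place of $L$. Theorem 3 gives a set $P$ with
$$d[X_0;U_P]\ll\Big(\frac\xi{\log n}+\frac1{n^2}\Big)\log|R|.$$
Put $a=\log|R_P|/\log|R|$. By (4.2) and (8.2),
$$d[X_0;U_P]\ge\tfrac12\big((1-a)\rho+a(1-\rho)\big)\log|R|-O(D)\ge\big(\tfrac12-O(\theta)\big)\xi\log|R|.$$
Since $\xi\ge1/n$, this is a contradiction for large $n$. The claim and Theorem 2 follow. ∎

### Proof of Theorem 1

Let $f$ be the characteristic polynomial of the recurrence. Its roots are distinct, so $R=\mathbb F_p[T]/(f)$ is a product of fields. We have $u(x)=\psi_0(T^x)$ for a nonzero linear functional $\psi_0$ on $R$.

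Put $n=12t/\varepsilon$. Let $Q$ be as in Theorem 2, and let $k=\lceil Q\rceil$. We prove the bound with $\delta=\varepsilon/(24k)$, which suffices after enlarging $C$.

If $p^{\varepsilon/3}<e^Q$, then $p^\delta<4$ and the bound is trivial. Otherwise put $L=\lfloor p^{\varepsilon/2}\rfloor\ge p^{\varepsilon/3}$. With $\mathbb G=\mathbb Z$ and $\chi(x)=T^x$, the set $\Gamma=\{1,\dots,L\}$ is $(n,Q)$-admissible.

For a linear functional $\psi$, write $\hat\mu(\psi)=L^{-1}\sum_{x=1}^Le_p(\psi(T^x))$. Parseval's identity and Theorem 2 give
$$\sum_\psi|\hat\mu(\psi)|^{2k}\le|R|^{1/n}\le L^{1/4}.$$
Let $\psi\ne0$. The functionals $\psi(T^j\,\cdot)$ for $0\le j\le L^{1/2}$ are distinct, because $T^i-1$ is a unit for $0<i<p^\varepsilon$. Their Fourier coefficients differ from $\hat\mu(\psi)$ by at most $2L^{-1/2}$. Hence
$$|\hat\mu(\psi)|\le L^{-1/(8k)}+2L^{-1/2}\le3p^{-\delta}.$$

Split $\{1,\dots,N\}$ into blocks of length $L$, and apply this bound to each block. Fewer than $L\le Np^{-\varepsilon/2}$ terms remain, so the whole sum is at most $4Np^{-\delta}$. ∎
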